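\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Wf}{W_{\mathrm f}}
\newcommand{\Ws}{W_{\mathrm s}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
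\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\title{The Ceresa cycle and curves with many moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Clemens asked whether a curve with algebraically trivial Ceresa cycle must be hyperelliptic. We prove this for every complex curve with at least $55$ moduli, whatever its genus. More precisely, a family of nonhyperelliptic curves whose Ceresa cycles are torsion modulo algebraic equivalence has at most $54$ moduli. For a curve over a valued field of residue characteristic zero, the result applies as soon as its tropical curve has $55$ rationally independent edge lengths.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq 3$, embedded in its Jacobian, and let $C^-$ be its image under $-1$. The \emph{Ceresa cycle} $C-C^-$ is homologous to zero. Ceresa \cite{Ceresa} proved that it is not algebraically equivalent to zero when $C$ is very general. It is algebraically trivial when $C$ is hyperelliptic, and Clemens asked whether the converse holds \cite[Question 8.5]{Hain87}. If one ignores torsion, there are exceptions. They include a plane quartic \cite{BS}, one-parameter families in genus $4$ and $5$ \cite{QZ}, and the two-parameter family of Picard curves \cite{LS}. All of these have very few moduli. We show that this is forced, uniformly in the genus.

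Corey and Li \cite{CL} proved a combinatorial form of the converse: the Ceresa--Zharkov class of a graph is trivial exactly when the graph is of hyperelliptic type. Their class has an independent variable for each edge, so their theorem concerns generic edge lengths. For algebraic curves, the closest earlier result is due to Pirola and Zucconi \cite{PZ}. They showed that the hyperelliptic locus is the only subvariety of $M_g$ of dimension at least $2g-1$ on which the Abel--Jacobi image of the Ceresa cycle is torsion. More recently, the Ceresa normal function was shown to have maximal rank on $M_g$ \cite{GZ,Hain24}, and the positive-dimensional part of its torsion locus was shown not to be Zariski dense \cite{KT}. Our main theorem replaces $2g-1$ by an absolute constant, and it applies to algebraic equivalence.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $Z\subset M_g$ be an irreducible subvariety of dimension at least $55$. The Ceresa cycle of a very general curve in $Z$ is torsion modulo algebraic equivalence if and only if $Z$ lies in the hyperelliptic locus.
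\end{theorem*}

Thus Clemens's question has a positive answer for every curve whose field of moduli has transcendence degree at least $55$ (Corollary \ref{cor:trdeg}). On the tropical side, $55$ independent edge lengths suffice, however large the graph is, and the conclusion concerns the curve itself (Corollary \ref{cor:trop}).

The main difficulty comes from endomorphisms. Algebraic triviality only places the normal function in an abelian subvariety of the intermediate Jacobian. This subvariety is large when the Jacobian has many factors, or factors of high multiplicity. We use the adjoint forms of Collino and Pirola \cite{CP}, developed further in \cite{PZ,GST,PT}, to show that suitably degenerate Kodaira--Spencer classes of the family are supported on special divisors. We then let these classes vary in a projective variety. A comparison of degrees of vector bundles on that variety shows that the endomorphisms contribute nothing, and this contradicts Max Noether's theorem. Along the way we prove that nonhyperelliptic families with two holomorphic forms of constant periods have at most two moduli (Theorem \ref{thm:flat}).

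The method needs several deformation directions, so it says nothing about curves over number fields. We have not tried to make the constant optimal. The proof uses only the Abel--Jacobi image, and the largest nonhyperelliptic examples known to us are the Picard curves and Deng's surface of plane quartics \cite{Deng}.

\begin{question*}
Can $55$ be replaced by $3$?
\end{question*}

In \S\ref{sec:background} we recall the derivative of the normal function and describe how the Mumford--Tate group constrains it. In \S\ref{sec:kernel} we study the kernel of a single Kodaira--Spencer class. Families with constant periods are treated in \S\ref{sec:flat}, and the main theorem is proved in \S\ref{sec:main}.

\section{Background}\label{sec:background}

\subsection{Kodaira--Spencer classes and linear series}

Until \S\ref{sec:proof}, the curve $C$ is nonhyperelliptic. Write $K$ for its canonical bundle, $H=H^1(C,\C)$, $W=H^0(K)$, and $W(-D)=H^0(K-D)$. Noether's theorem says that $\Sym^2W\to H^0(2K)$ is surjective. Clifford's theorem says that $2(h^0(D)-1)<\deg D$ whenever $D>0$ and $\dim W(-D)\geq2$.

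For $k\in W^*$, let $\bar\omega_k$ be the antiholomorphic form with $k(u)=\int\bar\omega_k\wedge u$. A class $\xi\in H^1(T_C)$ is represented by a smooth Beltrami form, and its contraction $\xi\cdot u$ with $u\in W$ is a $(0,1)$-form. We also write $\xi$ for the symmetric form $\xi(u,v)=\int\xi\cdot u\wedge v$ and for the associated map $W\to W^*$. There are smooth functions $a_u$, linear in $u$, such that
\begin{equation}\label{eq:a}
\xi\cdot u=\bar\omega_{\xi u}+\db a_u .
\end{equation}
Let $\mathsf P$ be the orthogonal projection from smooth $(1,0)$-forms to $W$, and set
\[
m(u,v)=m_\xi(u,v)=\mathsf P(a_uv-a_vu).
\]
The $a_u$ are unique up to constants $x(u)$, where $x\in W^*$. Changing this \emph{normalization} adds $x(u)v-x(v)u$ to $m(u,v)$. Up to normalization, $m$ depends only on the class of $\xi$.

A \emph{progression with ratio $z$} is a space of the form $s\cdot\langle1,z,\dots,z^j\rangle$, where $z\in\C(C)$ is nonconstant. The next lemma is Hopf's inequality with its equality case; compare \cite{BSZ}.

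\begin{lemma}\label{lem:hopf}
Let $A_1,A_2\subset\C(C)$ be finite-dimensional subspaces of dimension at least $2$. Then $\dim A_1A_2\geq\dim A_1+\dim A_2-1$. If equality holds, then $A_1$ and $A_2$ are progressions with a common ratio.
\end{lemma}

\begin{proof}
The inequality follows by counting orders of vanishing at a point. Replacing $A_1$ by its hyperplane of elements of nonminimal order at a point lowers $\dim A_1A_2$, so it preserves equality. In the equality case we therefore reach a pencil $s\langle1,z\rangle$ with $\dim(A_2+zA_2)=\dim A_2+1$. Each space $\{x: x,zx,\dots,z^{i+1}x\in A_2\}$ then has codimension at most one in the preceding one. Hence $A_2$ is a progression with ratio $z$. Now reduce $A_2$ to a pencil by working at a pole of $z$. The same argument shows that $A_1$ is a progression with ratio $z$.
\end{proof}

\subsection{The Ceresa normal function}

By a \emph{family} we mean a polydisc $B$, embedded as a locally closed complex submanifold in the nonhyperelliptic part of Teichm\"uller space, together with its universal curve $\cC\to B$ and a section. We identify the cohomology groups of the fibers. The Abel--Jacobi image of the Ceresa cycle is a smooth map
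\[
\nu:B\to \textstyle\bigwedge^3H_1(C,\R)/\bigwedge^3H_1(C,\Z).
\]
Call $B$ \emph{Ceresa trivial} if there is a subspace $N\subset\bigwedge^3H_1(C,\Q)$ such that
\begin{itemize}
\item[-] at every point of $B$, it is a sub-Hodge structure that annihilates $\bigwedge^3W$, and
\item[-] the derivative $d\nu$ takes values in $N_\R$.
\end{itemize}
This property passes to subfamilies. We may enlarge $N$, and we assume that it contains the product of $H_1(C,\Q)$ with the intersection form.

\begin{lemma}\label{lem:baire}
Let $Z\subset M_g$ be an irreducible subvariety whose very general curve is nonhyperelliptic and has torsion Ceresa cycle modulo algebraic equivalence. Then there is a Ceresa trivial family of dimension $\dim Z$.
\end{lemma}

\begin{proof}
The Abel--Jacobi images of algebraically trivial $1$-cycles lie in the subtorus of a sub-Hodge structure $N$ that annihilates the holomorphic $3$-forms \cite[\S12.2]{Voisin}. Take a family that is open in the preimage of $Z$. For each rational subspace $N$ and each $j\geq1$, consider the set where $N$ is such a sub-Hodge structure and $j\nu$ lies in its subtorus. These countably many closed sets cover the very general points. By Baire's theorem, one of them has nonempty interior.
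\end{proof}

View $m_\xi$ as the element of $\bigwedge^3H^*$ that sends $u\wedge v\wedge\bar w$ to $\int m_\xi(u,v)\wedge\bar w$ and vanishes on the other Hodge types. The following is a form of Harris's variational formula \cite{Harris}.

\begin{proposition}\label{prop:harris}
If $B$ is Ceresa trivial and $\xi$ is tangent to $B$, then $m_\xi\in N_\C$ in every normalization.
\end{proposition}

\begin{proof}
The Jacobians form a flat bundle of real tori. So each $h\in H$ pulls back to a closed form $\theta_h$ on $\cC$ that is harmonic on the fibers. Lift the tangent vector to a smooth $(1,0)$-field $\tilde\xi$ along $C$, so that $\db\tilde\xi$ represents $\xi$. By Stokes's theorem,
\[
d\nu(\xi)(h_1\wedge h_2\wedge h_3)=2\int_C\tilde\xi\lrcorner(\theta_{h_1}\wedge\theta_{h_2}\wedge\theta_{h_3}).
\]
Over a disc tangent to $\xi$, extend $u\in W$ to holomorphic forms $u_t$ with classes $u+t\bar\omega+O(t^2)$, where $\bar\omega$ is antiholomorphic. The multivalued function $\int u_t$ is holomorphic on the total space. Its derivative along $\tilde\xi$ is $\theta_u(\tilde\xi)+\int\bar\omega$. Applying $\db$ shows that $a_u=\theta_u(\tilde\xi)$ satisfies \eqref{eq:a}. Hence $2m_\xi$ is a Hodge component of $d\nu(\xi)$, and so lies in $N_\C$. A change of normalization adds the product of an element of $H^*$ with the intersection form.
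\end{proof}

\subsection{Blocks}\label{sec:blocks}

Let $B$ be Ceresa trivial, and let $G$ be the Mumford--Tate group of a very general fiber. The period map of $B$ lands in a product of irreducible Hermitian symmetric domains, attached to simple factors of $G_\R$. Let $\fg_\beta$ be the complexified Lie algebras of the factors in which the period map is nonconstant. Let $r_\beta\geq1$ be its generic rank in the factor $\beta$.

Both $H$ and $N_\C$ are $G$-modules with only two Hodge types. Consequently, each of their irreducible $\bigoplus\fg_\beta$-constituents is either trivial, or a module over a single $\fg_\beta$ on which the Hodge grading takes two values. In particular
\[
H=H_{\mathrm f}\oplus\bigoplus_\beta H_\beta,\qquad W=\Wf\oplus\bigoplus_\beta W_\beta,
\]
where $H_\beta=\fg_\beta H$ and $H_{\mathrm f}$ is the space of invariants. We call the $W_\beta$ \emph{blocks}. The part $\fp_\beta\subset\fg_\beta$ of type $(-1,1)$ is a space of symmetric forms on $W_\beta$ with no common kernel. Every tangent vector to $B$ is a sum $\xi=\sum\xi_\beta$ with $\xi_\beta\in\fp_\beta$. The subspace $\Wf\subset H$ is constant on $B$. Every rational sub-Hodge structure of $H$ with constant Hodge decomposition lies in $H_{\mathrm f}$, since $\fg_\beta$ acts faithfully on each of its nontrivial modules.

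By Satake's classification \cite{Satake}, \cite[\S1.3]{Deligne}, each block is of one of three kinds.
\begin{itemize}
\item[-] \emph{Classical.} The real form is $\mathfrak{sp}_{2d}$, or $\mathfrak{so}^*(2d)$ with $d\geq5$, or $\mathfrak{su}(p,q)$ with $p\geq q\geq2$ and $p\geq3$. The constituents of $H_\beta$ are the standard module and its dual.
\item[-] \emph{Spin.} The real form is $\mathfrak{so}(2,d)$ with $d\geq4$, and the constituents are spin or half-spin modules. Here $\fp_\beta=\C^d$ acts by Clifford multiplication.
\item[-] \emph{Ball.} The real form is $\mathfrak{su}(p,1)$ with $p\geq2$, and the constituents are exterior powers of the standard module. As $H_\beta$ is self-dual, $W_\beta$ has a summand $\bigwedge^j\C^p$ with $1\leq j\leq(p+1)/2$, on which $\fp_\beta=(\C^p)^*$ acts by contraction.
\end{itemize}
For a classical block we write $W_\beta^\pm=V^\pm\otimes U^\pm$, where $U^-$ is dual to $U^+$ and $\dim V^+\geq\dim V^-$. In the unitary case $W_\beta=W_\beta^+\oplus W_\beta^-$. In the other cases $W_\beta=W^+_\beta=W^-_\beta$. An element $X\in\fp_\beta$ pairs $W^+_\beta$ with $W^-_\beta$ through the duality of $U^\pm$ and a bilinear form $X_V$ on $V^+\times V^-$.

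Call an endomorphism of $W_\beta$ \emph{admissible} if it is the restriction of a $\fg_\beta$-endomorphism of $H_\beta$ that is self-adjoint for the intersection form. An admissible map is self-adjoint for every $X\in\fp_\beta$. On a classical block it acts as $1\otimes F$ on $W_\beta^+$ and as $1\otimes F^t$ on $W_\beta^-$.

\begin{lemma}\label{lem:structure}
Let $\xi$ be tangent to $B$, and let $m=m_\xi$.
\begin{enumerate}
\item For $X\in\bigoplus\fp_\beta$, we have $X(m(u,v),w)+X(m(v,w),u)+X(m(w,u),v)=0$.
\item For $u\in\Wf$, the map induced by $m(u,\cdot)$ on $W/\Wf$ preserves the blocks and is self-adjoint for all such $X$. It is admissible on classical and spin blocks.
\item Suppose that $\dim\Wf\leq1$ and all blocks are classical. Then
\begin{equation}\label{eq:F}
m(u,v)=F(u)v-F(v)u,
\end{equation}
where $F(u)$ is linear in $u$, preserves $\Wf$ and the blocks, and is admissible on each block.
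\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) says that $X\cdot m\in N_\C$ annihilates $\bigwedge^3W$. For $u\in\Wf$ it gives the self-adjointness in (2). Taking $X\in\fp_\gamma$ and $v\in W_\beta$ with $\gamma\neq\beta$ shows that $m(u,v)$ has no component in $W_\gamma$.

Suppose $\beta$ is classical or spin. A comparison of central characters shows that no module in the list above occurs in $H_\beta\otimes H_\beta$. So if $a$ lies in a summand of $H$ other than $H_\beta$, the form $m(a,\cdot,\cdot)$ on $H_\beta$ is $\fg_\beta$-invariant. Invariant alternating forms on $H_\beta$ correspond to admissible maps. This proves (2).

For (3), note that $m$ has no component involving three different summands of $H$, since two factors $\fg_\beta$ would act nontrivially on it. Its component in $\bigwedge^3H_\beta^*$ lies in a sum of copies of the standard module and its dual. By the first fundamental theorem of invariant theory in degree four, that component is a sum of products of an invariant alternating form with a linear form. The remaining components are of the same shape, by the previous paragraph and because $\dim H_{\mathrm f}\leq2$. This is \eqref{eq:F}.
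\end{proof}

\section{The kernel of a Kodaira--Spencer class}\label{sec:kernel}

\subsection{Split subspaces}

Fix $\xi\in H^1(T_C)$. For $u,v\in\ker\xi$, the form $a_uv-a_vu$ is holomorphic, and hence equal to $m(u,v)$. It is the adjoint form of \cite{CP}. Let $A\subset\ker\xi$ have dimension at least $2$. Call $A$ \emph{closed} if $m(A,A)\subset A$. Call it \emph{split} if $m(A,A)=0$ in some normalization; this normalization is then unique on $A$. If $\xi$ is tangent to a Ceresa trivial family, then $\ker\xi$ is closed, by Lemma \ref{lem:structure}(1) with $X=\xi$.

\begin{lemma}\label{lem:dichotomy}
A closed subspace is split or is a progression.
\end{lemma}

\begin{proof}
The pairs $(a_u+c,u)$, with $u\in A$ and $c\in\C$, form a space $\tilde A$ of holomorphic sections of the extension of $K$ by $\cO$ with class $\xi$. As $A$ is closed, the determinant maps $\bigwedge^2\tilde A$ to $A$. Put $\sigma=(1,0)$, and choose $s\in\tilde A$ lifting some $u\neq0$. Then $s\wedge\cdot$ induces an endomorphism of $\tilde A/\langle\sigma,s\rangle=A/\C u$. An eigenvector $s'$ satisfies $s\wedge s'=c\,\sigma\wedge s'+c'\sigma\wedge s$, that is, $(s-c\sigma)\wedge(s'+c'\sigma)=0$.

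So some line subbundle meets $\tilde A$ in a space $A_1$ of dimension at least $2$, and $\sigma\notin A_1$. The quotient $A_2=\tilde A/A_1$ consists of sections of the quotient line bundle, and $A_1A_2\subset A$. If $\dim A_2=1$, then $A_1$ maps isomorphically to $A$, so $A$ is split. Otherwise Lemma \ref{lem:hopf} applies, since $\dim A=\dim A_1+\dim A_2-1$. It shows that $A=A_1A_2$ is a progression.
\end{proof}

\subsection{Classes with split kernel}\label{sec:split}

Suppose that $E=\ker\xi$ is split, and normalize $m$ to vanish on $E\times E$. Then $\tilde\eta=a_u/u$ does not depend on $0\neq u\in E$. It is a vector field with $\db\tilde\eta=\xi$ away from finitely many points. Locally it is the sum of a smooth field and a meromorphic one. Let $D=D_\xi$ be its polar divisor. Its principal part $\eta$ is a generator of $T_C(D)|_D$.

Write $\res$ for $-2\pi i$ times the sum of the residues along $D$. Stokes's theorem gives $\xi(w,w')=\res(\eta ww')$, so $W(-D)\subset E$. Conversely, $\tilde\eta u$ is smooth for $u\in E$. Therefore
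\[
E=W(-D).
\]
This is the adjoint theorem of \cite{CP,PZ}.

Fix a smooth $2$-form $\mu$ on $C$ with integral $1$. For $u\in W$ and $k\in W^*$, let $\tau(u,k)$ be the smooth $(1,0)$-form determined by
\begin{equation}\label{eq:tau}
\db\tau(u,k)=\bar\omega_k\wedge u-k(u)\mu,\qquad \mathsf P\tau(u,k)=0 .
\end{equation}
The bilinear map $\tau$ does not depend on $\xi$. For $w\in W$, put $b_w=\tilde\eta w-a_w$. This function has principal part $\eta w$, and $\db b_w=\bar\omega_{\xi w}$ away from $D$.

\begin{lemma}\label{lem:identities}
For $u,v\in E$ and $w,w'\in W$, we have
\begin{align}
m(u,w)+\tau(u,\xi w)&=b_wu,\label{eq:key}\\
v\,m(u,w)-u\,m(v,w)&=u\,\tau(v,\xi w)-v\,\tau(u,\xi w),\label{eq:quad}\\
\xi(m(u,w),w')+\xi(m(u,w'),w)&=\res(\eta^2uww').\label{eq:square}
\end{align}
\end{lemma}

\begin{proof}
The form $b_wu=a_uw-a_wu$ is smooth. Its projection is $m(u,w)$, and its $\db$ is $\bar\omega_{\xi w}\wedge u$. This gives \eqref{eq:key}, and \eqref{eq:quad} follows. Next, $\xi(m(u,w),w')=\int\db b_{w'}\wedge b_wu$. So the left side of \eqref{eq:square} is the integral of $\db(b_wb_{w'}u)$ over $C\setminus D$. As $u$ vanishes on $D$, the principal part of $b_wb_{w'}u$ is $\eta^2uww'$.
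\end{proof}

The form $\res(\eta xy)$ is nondegenerate on $H^0(K|_D)$, and also on its subspace $W/E$. Let $\Pi$ be the orthogonal projection to $W/E$. For $u\in E$, put $\phi_u=\frac12\eta u\in H^0(\cO_D)$, and let $f_u$ be the endomorphism of $W/E$ induced by $m(u,\cdot)$.

\begin{lemma}\label{lem:commutator}
Let $u,v\in E$, and suppose that $f_u$ and $f_v$ are self-adjoint for $\xi$.
\begin{enumerate}
\item If $f_u=0$, then $u\in W(-2D)$.
\item As maps $W/E\to H^0(K|_D)$, we have $\phi_uf_v-\phi_vf_u=f_uf_v-f_vf_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\deg D<2g-2$, Noether's theorem shows that the products $ww'$ span $H^0(2K|_D)$. If $f_u=0$, then \eqref{eq:square} gives $\phi_u=0$. This proves (1).

By \eqref{eq:square}, $f_u=\Pi\phi_u$ and $f_v=\Pi\phi_v$ on $W/E$. If $\Pi x=0$, then $\eta x$ is the principal part of a function $h\in H^0(\cO(D))$. Hence $\phi_ux=\frac12hu|_D$ lies in $W/E$. Taking $x=\phi_vw-f_vw$ gives $\phi_u\phi_vw-\phi_uf_vw\in W/E$. Exchange $u$ and $v$ and subtract. We find that $\phi_uf_vw-\phi_vf_uw$ lies in $W/E$, so it equals its image under $\Pi$.
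\end{proof}

\subsection{Spin and ball blocks}

Let $T$ be a tangent space to a Ceresa trivial family.

\begin{lemma}\label{lem:finite}
Let $u,v\in W$ be independent. Only finitely many of the spaces $\ker\xi$, for $\xi\in T$, contain both $u$ and $v$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:dichotomy}. A split kernel is $W(-D)$ for some $D\leq\dv u$. A progression with ratio $z$ that contains $u$ has the form $u\cdot z^*H^0(\PP^1,\cO(Z))$, where $Z$ is effective and $z^*Z\leq\dv u$. If it also contains $v$, then $\C(z)$ is one of the finitely many fields between $\C(u/v)$ and $\C(C)$.
\end{proof}

\begin{corollary}\label{cor:classical}
A block with $r_\beta\geq8$ is classical.
\end{corollary}

\begin{proof}
Work at a general point of $B$, and choose a plane in the image of $T\to\fp_\beta$. For a spin block, choose it isotropic. Its nonzero elements then have infinitely many different kernels, whose intersection has dimension $\frac14\dim W_\beta\geq2$. For a ball block, the kernels $\bigwedge^j\ker X\subset\bigwedge^j\C^p$ are again infinite in number. They contain a fixed $\bigwedge^j\C^{p-2}$, which has dimension at least $2$. Both cases contradict Lemma \ref{lem:finite}.
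\end{proof}

\section{Families with constant periods}\label{sec:flat}

Call a subspace $A\subset H$ \emph{constant} on a family if it lies in $W$ at every point. The purpose of this section is to prove the following.

\begin{theorem}\label{thm:flat}
A Ceresa trivial family with a constant subspace of dimension at least $2$ has dimension at most $2$.
\end{theorem}

We first show that such a family consists of covers of a fixed curve.

\begin{lemma}\label{lem:flatsplit}
After shrinking such a family, $\ker\xi$ is split for every tangent vector $\xi$ at every point.
\end{lemma}

\begin{proof}
Take independent $u,v$ in the constant subspace. Shrink $B$ so that the maps $u/v:C\to\PP^1$ have constant ramification type. Then every $\xi$ is the pullback of a Beltrami form on $\PP^1$ that vanishes near the branch points.

By Lemma \ref{lem:dichotomy}, we may suppose that $\ker\xi=s\langle1,z,\dots,z^j\rangle$. As $u/v\in\C(z)$, the form $\xi$ is also the pullback by $z$ of a Beltrami form vanishing near the branch points of $z$. Holomorphic forms have trace zero under $z$. So for $w\in\ker\xi$, the trace of $a_w$ is holomorphic on $\PP^1$, and we normalize it to be zero. For $w,w'\in\ker\xi$, the function $m(w,w')/s=a_w(w'/s)-a_{w'}(w/s)$ then has trace zero. It also lies in $\C(z)$, so it vanishes.
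\end{proof}

The next lemma is a relative Castelnuovo--de Franchis theorem, as in \cite{GST,PT}.

\begin{lemma}\label{lem:cdf}
Let $A$ be constant on a family and split for all its tangent vectors. Let $z=u/v$, where $u,v\in A$ are independent. Then there are a curve $C_A$ and a holomorphic map $\cC\to C_A$ such that $A$ consists of pullbacks of holomorphic forms. On each fiber, the function field of $C_A$ is generated by $z$ and the functions $w/dz$, for $w\in A$.
\end{lemma}

\begin{proof}
Since its periods are constant, each $w\in A$ extends to the closed holomorphic form $\theta_w$ on $\cC$, and we may take $a_w=\theta_w(\tilde\xi)$. Because $A$ is split, there are unique $1$-forms $x_w$ on $B$ such that the forms $w'=\theta_w-x_w$ are all proportional. The $x_w$ are holomorphic, as they solve holomorphic linear equations.

Differentiating $u'=zv'$ gives $dz\wedge v'=z\,dx_v-dx_u$. Contraction with a vertical vector shows that $v'$ is proportional to $dz$. Hence $dx_u=z\,dx_v$, and both sides vanish because $z$ is nonconstant on the fibers. The same applies to any pair in $A$. So every $w'=y_w\,dz$ is closed, and $dy_w\wedge dz=0$.

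The meromorphic map $(z,(y_w))$ therefore has rank one. It sends all fibers onto the same algebraic curve; let $C_A$ be its normalization. The forms $y_w\,dz$ are holomorphic on $C_A$, since their pullbacks are. Thus $C_A$ has genus at least $2$, and the map to it is holomorphic.
\end{proof}

The pullback of $H^1(C_A,\Q)$ has constant Hodge decomposition. So in the setting of Theorem \ref{thm:flat} we have $\dim\Wf\geq2$. Applying the lemma to $\Wf$, we get $\pi:\cC\to C_0$ with $\Wf=\pi^*H^0(K_{C_0})$. The blocks are orthogonal to $H_{\mathrm f}$, so they consist of forms of trace zero under $\pi$.

Work at a general point of $B$, with tangent space $T$. Near it the branch points $t_i\in C_0$ are distinct and vary holomorphically. Choose a linear form $\ell$ on each line in $T^*$ spanned by a nonzero $dt_i$. These forms span $T^*$. Let $D_\ell$ be the part of the ramification divisor over the $t_i$ with $dt_i\in\C^*\ell$, and put $D=\sum D_\ell$.

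Normalize $m_\xi$, linearly in $\xi$, so that $a_u=(\pi^*u)(\tilde\xi)$ for $u\in H^0(K_{C_0})$. Then $m_\xi$ vanishes on $\Wf\times\Wf$. In coordinates where $\pi=t_i+x^j$, the principal part of $\tilde\eta$ is $dt_i(\xi)\,\partial_x/(jx^{j-1})$. Hence
\[
\eta(\xi)=\sum_\ell\ell(\xi)\eta_\ell,\qquad D_\xi=\sum_{\ell(\xi)\neq0}D_\ell,
\]
where $\eta_\ell$ is a fixed generator of $T_C(D_\ell)|_{D_\ell}$. For $u\in\Wf$, let $F_\xi(u)$ be the map induced by $m_\xi(u,\cdot)$ on $W/\Wf$. It kills the image of $\ker\xi$, because $\ker\xi$ is split.

\begin{lemma}\label{lem:rankone}
If $r_\beta\geq2$, then $F_\xi(u)$ vanishes on $W_\beta$ for all $\xi\in T$ and $u\in\Wf$.
\end{lemma}

\begin{proof}
Every kernel contains $\Wf$, so there are finitely many kernels by Lemma \ref{lem:finite}. In a ball block, $\ker\xi_\beta$ determines $\xi_\beta$ up to scalars. Hence $\beta$ is classical or spin, and $F_\xi(u)$ is admissible on $W_\beta$.

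If $\xi_\beta$ is singular, then it has a nonzero kernel in each constituent of $H_\beta$ or in its dual. An admissible map acts only on the multiplicity spaces and is self-adjoint. As $F_\xi(u)$ kills the kernel, it vanishes on $W_\beta$ for such $\xi$. We may therefore assume that $\xi_\beta$ is invertible for general $\xi$.

Put $e_\xi(u)=F_\xi(u)\xi_\beta^{-1}\in\Sym^2W_\beta$. The trace-zero part of \eqref{eq:quad} shows that $v\,e_\xi(u)k-u\,e_\xi(v)k$ is independent of $\xi$, for $k\in W_\beta^*$ and $u,v\in\Wf$. Regard $e_\xi(u)-e_{\xi'}(u)$ as a bidifferential on $C\times C$. It has the form $u(p)\gamma(p,q)$, with $\gamma$ independent of $u$. It is symmetric for all $u\in\Wf$, which forces $\gamma=0$.

Thus $F_\xi(u)=e(u)\xi_\beta$ on $W_\beta$ for all $\xi$, with $e(u)$ constant and symmetric. As $r_\beta\geq2$, some $\xi'_\beta$ is singular and nonzero. Then $e(u)\xi'_\beta=0$, and transposing gives $\xi'_\beta F_\xi(u)=0$ for all $\xi$. But $\fg_\beta$ acts faithfully on the image of any nonzero $\fg_\beta$-endomorphism of $H_\beta$. So $F_\xi(u)=0$ on $W_\beta$.
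\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $Q$ be the image of $W$ in $H^0(K|_D)$, and $Q_\ell$ its image in $H^0(K|_{D_\ell})$. The codimension of $Q_\ell$ is $p_\ell=h^0(D_\ell)-1$. We first show that $Q=\bigoplus Q_\ell$.

On a block with $r_\beta=1$, the map $F_\xi(u)$ is linear in $\xi$ and kills $\ker\xi_\beta$. So it equals $e(u)\xi_\beta$ for a constant $e(u)$. By Lemma \ref{lem:rankone}, this holds on every block. Now suppose that $\sum\xi_iw_i=0$, with $\xi_i\in T$ and $w_i\in W$. The corresponding functions $b_{w_i}$ add up to a meromorphic function $h$ with principal part $\sum\eta(\xi_i)w_i$. By \eqref{eq:key}, $hu=\sum m_{\xi_i}(u,w_i)$ for $u\in\Wf$, and this lies in $\Wf$ because $\sum F_{\xi_i}(u)w_i=0$. So $h$ is constant, and $\sum\eta(\xi_i)w_i=0$.

It follows that $\sum_\xi\eta(\xi)Q$ injects into $W(-D)^\perp$, which has dimension $\dim Q$. Hence $Q$ is stable under $\eta(\xi')/\eta(\xi)$ for general $\xi,\xi'$. This function takes distinct constant values on the $D_\ell$, so $Q=\bigoplus Q_\ell$. In particular,
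\begin{equation}\label{eq:additive}
h^0(D_\ell+D_{\ell'})=p_\ell+p_{\ell'}+1\qquad(\ell\neq\ell').
\end{equation}

A block with $r_\beta=1$ lies in $\ker\xi=W(-D_\xi)$ for all $\xi$ in a hyperplane, but not for all $\xi\in T$. So this hyperplane is $\ker\ell$ for some $\ell$, and $W_\beta$ maps into $Q_\ell$. Let $W_\ell$ be the sum of the blocks attached to $\ell$ in this way. For general $\xi\in T$ and $u\in\Wf$, the function $\eta u$ is a unit on $D$. The form \eqref{eq:square} therefore has rank at least $\deg D_\ell-2p_\ell$ on $Q_\ell$. It equals $2\xi(F_\xi(u)w,w')$, so Lemma \ref{lem:rankone} and Clifford's theorem give
\begin{equation}\label{eq:rank}
\dim\bigl(W_\ell|_{D_\ell}\bigr)\geq\deg D_\ell-2p_\ell>0 .
\end{equation}

Suppose that $\ell_1,\ell_2,\ell_3$ are independent. For $j=1,2$, let $B_j$ be the subfamily through our point on which one branch point belonging to each of $\ell_1,\dots,\ell_j$ is fixed. The point is general, so the proportionalities between the $dt_i$ and the period maps of rank one persist nearby. Thus $\Wf+W_{\ell_1}+\dots+W_{\ell_j}$ is constant on $B_j$. Lemma \ref{lem:cdf} gives maps
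\[
C\to C_2\to C_1\to C_0 .
\]
The forms on $C_j$ are constant on $B_j$, while $W_{\ell_{j+1}}$ is not. So $C\to C_2$ and $C_2\to C_1$ are not isomorphisms, and $\rho:C\to C_1$ has degree at least $4$.

Let $R$ be the part of the ramification divisor of $C_1\to C_0$ over the branch points belonging to $\ell_1$. Then $\rho^*R\leq D_{\ell_1}$, and a form vanishing on $R$ pulls back to a form vanishing on $D_{\ell_1}$. As $W_{\ell_1}$ comes from $C_1$, the left side of \eqref{eq:rank} is at most $\deg R\leq\frac14\deg D_{\ell_1}$. Hence $p_{\ell_1}\geq\frac38\deg D_{\ell_1}$, and the same holds for $\ell_2$. By \eqref{eq:additive} and Lemma \ref{lem:hopf}, $H^0(\cO(D_{\ell_1}))$ is a progression, with ratio $z$, say. Then $p_{\ell_1}\deg z\leq\deg D_{\ell_1}$, so $\deg z\leq2$. This is impossible on a nonhyperelliptic curve.
\end{proof}

\section{Ceresa trivial families and hyperelliptic curves}\label{sec:main}

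We now show that a Ceresa trivial family has dimension at most $54$. Suppose that $B$ is Ceresa trivial and $\dim B\geq55$.

\subsection{A degeneracy locus}

Call a block \emph{large} if $r_\beta\geq53$. Let $\Ws$ be the sum of $\Wf$ and the blocks that are not large. We claim that $\dim\Ws\leq1$. Otherwise, fix the periods of one such block of dimension at least $2$, or of at most two blocks of dimension $1$. This gives a subfamily of codimension at most $52$ with a constant subspace of dimension at least $2$, contrary to Theorem \ref{thm:flat}. A block of dimension $1$ is of type $\mathfrak{sp}_2$. So by Corollary \ref{cor:classical} all blocks are classical, and \eqref{eq:F} holds.

From now on we fix a general point of $B$, with curve $C$ and tangent space $T$. Choose a large block $\alpha$ for which $n=\dim U^+$ is maximal, and write $W_\alpha^+=V\otimes U$. For $\xi\in T$, put
\[
E=\ker\xi,\qquad E_1=E\cap(V\otimes U)=V_1\otimes U .
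\]
Let $\Sigma\subset\PP(T)$ be the locus where $\Ws\subset E$ and $\dim V_1\geq7$. The first condition is linear of codimension at most $1$. The second is determinantal of codimension at most $49$. So $\Sigma$ is nonempty, and its components have codimension at most $50$.

\begin{lemma}\label{lem:Esplit}
For $\xi\in\Sigma$, the kernel $E$ is split.
\end{lemma}

\begin{proof}
Write $E=E_1\oplus E'$, where $E'$ is the part of $E$ in the other summands of $W$. For a hyperplane $V'\subset V_1$, the space $E(V')=(V'\otimes U)\oplus E'$ is closed by \eqref{eq:F}.

Suppose that $E(V')$ is split for general $V'$. Apply this to the coordinate hyperplanes of a general basis of $V_1$. The resulting normalizations agree on pairwise intersections, so they extend to a normalization on $E$. Any two vectors of an adapted basis of $E$ lie in one of these subspaces. Hence $E$ is split.

So if $E$ is not split, then $E$ and the general $E(V')$ are progressions, with ratios $z$ and $z'\in\C(z)$. The degree of $z'$ as a function of $z$ is at most $(\dim E-1)/(\dim E-n-1)$, which is less than $2$. Therefore $E(V')$ has a base point as a subsystem of the complete system $E$ on $\PP^1$. Evaluation at that point is a nonzero element of $V'^\perp\otimes U^*$, so the point determines $V'$. This is absurd, since $V'$ depends on at least six parameters.
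\end{proof}

Normalize $m$ to vanish on $E\times E$. For $u\in E$, the map $f_u$ of \S\ref{sec:split} is induced by $F(u)$, so it is self-adjoint. Moreover,
\begin{equation}\label{eq:singular}
\text{for $u\in E_1$, the map $F(u)$ vanishes on $\Ws$ and on every block where $\xi$ is singular.}
\end{equation}
Indeed, $F(u)w=F(w)u$ for all $w\in E$. If $w$ lies in $\Ws$ or in a block other than $\alpha$, the two sides lie in different summands, so $F(u)w=0$. For the block $\alpha$, take $u=x\otimes\theta$ and $w=x'\otimes\theta'$ with $x,x'\in V_1$ independent; again $F(u)w=0$. Finally, an admissible map that kills a nonzero subspace $x'\otimes U^\pm$ is zero.

Choose a dense open subset of a component of $\Sigma$ on which $\dim E$ is constant and $\xi\mapsto D_\xi$ is a morphism to a symmetric power of $C$. If its image has dimension at least $2$, call this open set $Y^\circ$. Otherwise, let $Y^\circ$ be a component of a fiber. In both cases $Y^\circ$ has codimension at most $51$ in $\PP(T)$. Let $Y$ be a normal projective variety birational to $Y^\circ$, on which $D_\xi$ extends to a relative divisor $D\subset Y\times C$, and $E_1\subset E$ extend to subbundles of $W\otimes\cO_Y$.

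For $k=\xi w\in E^\perp$ and $u\in E$, set $\Theta(k)u=m(u,w)$. The normalization of $m$ outside $E$ changes $\Theta(k)$ by a multiple of the inclusion $\iota:E\to W$. So $\Theta$ is a rational section on $Y$ of the bundle $\Hom(E^\perp,\Hom(E,W)/\C\iota)$. By \eqref{eq:F} and \eqref{eq:singular},
\begin{equation}\label{eq:Theta}
\Theta(k)u=e(u)k+(1\otimes A_k)u\qquad(u\in E_1).
\end{equation}
Here $A_k\in\End(U)$ is defined modulo scalars, and $e(u)=\sum_\beta F(u)\xi_\beta^{-1}$, where the sum is over the blocks on which $\xi$ is invertible. The tensor $e(u)$ is symmetric.

\begin{proposition}\label{prop:regular}
The section $\Theta$ is regular on $Y$.
\end{proposition}

\begin{proof}
Suppose it has a pole along a divisor. Let $\bar\Theta$, $\bar e$ and $\bar A$ be the coefficients of the highest order of that pole, at a general point of the divisor. The right side of \eqref{eq:quad} has no pole, so $v\,\bar\Theta(k)u=u\,\bar\Theta(k)v$. Thus $\bar\Theta(k)$ is multiplication by a function $h_k\in\C(C)$, and some $h_k$ is nonconstant. Let $\mathcal A$ be the span of $1$ and the $h_k$, and write $\dim\mathcal A=j+1$ with $j\geq1$.

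Let $I$ be the sum of the images of the $\bar e(u)$, for $u\in E_1$. It meets $E_1$ trivially. If $h_k$ is constant, then $\bar e(u)k=0$ for all $u$, and by symmetry $k$ annihilates $I$. Since $E^\perp\to I^*$ is surjective, we get $\dim I\leq j$. By \eqref{eq:Theta}, there is a linear map $h\mapsto A_h$ from $\mathcal A$ to $\End(U)$ such that
\[
hu-(1\otimes A_h)u\in I\qquad(h\in\mathcal A,\ u\in E_1).
\]

The triples $(h,x,\theta)\in\PP(\mathcal A)\times\PP(V_1)\times\PP(U)$ with $A_h\theta=0$ form a projective variety of dimension at least $(j-1)+6$. On it, $h\cdot(x\otimes\theta)$ lies in $I$. Its coordinates are at most $j$ sections of an ample line bundle, so they have a common zero. But the product of a nonzero function and a nonzero form is nonzero.
\end{proof}

\begin{proposition}\label{prop:moves}
The divisors $D_y$, for $y\in Y$, form a family of dimension at least $2$.
\end{proposition}

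\begin{proof}
Otherwise $D$ and $E=W(-D)$ are constant, by the choice of $Y$. By Proposition \ref{prop:regular}, $\Theta$ is then constant. So for $u\in E$, the map $f_u\xi^{-1}:E^\perp\to W/E$ does not depend on $\xi\in Y^\circ$. On a large block $\beta$, this map is the tensor product of an endomorphism of $U^+$ with the inverse of the nondegenerate form induced by $\xi_V$. If it is nonzero, then $\xi_\beta$ is constant on $Y^\circ$ up to scalars. This is impossible, because $r_\beta-51\geq2$.

Hence $f_u=0$ for all $u\in E$. By Lemma \ref{lem:commutator}(1), $W(-2D)=W(-D)$. Riemann--Roch now gives $h^0(2D)=h^0(D)+\deg D$. As $D>0$, this contradicts Clifford's theorem.
\end{proof}

\subsection{The kernel bundle}

Our next aim is to determine $E_1$ on a curve in $Y$. We first remove the dependence of $A_k$ on $\xi$.

\begin{lemma}\label{lem:lift}
Every section of $W/E$ over $Y$ is the image of an element of $W$.
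\end{lemma}

\begin{proof}
Let $\sigma$ be a section. Forms in $E_y$ vanish on $D_y$ for every $y$, so $\sigma$ has a well-defined restriction to $D$. For general $q\in C$, the set $Y_q=\{y:q\in D_y\}$ is the preimage of an ample divisor under a morphism whose image has dimension at least $2$. It is therefore connected \cite[Theorem 3.3.3]{Laz}, and $\sigma(q)$ is constant on it. These values define a rational form on $C$. It has no poles, since its pullback to a component of $D$ dominating $C$ is regular. After subtracting it, we may assume that $\sigma$ vanishes at all moving points of $D_y$.

For general $y$, let $Z_y\leq D_y$ be the largest divisor on which $\sigma_y$ vanishes. Subdivisors of $D_y$ are parametrized by a finite scheme over $Y$, and $Y$ is normal. So $Z$ extends to a relative divisor, and $\sigma_y$ vanishes on $Z_y$ for all $y$.

Suppose $Z\neq D$. Take a component of $D-Z$, and let $j$ be its multiplicity in $Z$. Let $\Phi\subset Y$ be a component of its fiber over a general point $q$ of its image in $C$. On $\Phi$ we have $D_y\geq(j+1)q$ and $Z_y\geq jq$. So the $j$-th Taylor coefficient of $\sigma_y$ at $q$ is a regular function on $\Phi$, and hence is constant. By Proposition \ref{prop:moves}, $D_y$ is nonconstant on $\Phi$. So is $Z_y$, because it contains the moving points of $D_y$. Therefore $Z_y-jq$ contains $q$ for some $y\in\Phi$, and the coefficient is zero. This contradicts the maximality of $Z$. Thus $Z=D$, and $\sigma=0$.
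\end{proof}

Extend linear forms on $V\otimes U$ by zero on the other summands of $W$. For such forms $k\in E_1^\perp$ we have $e(u)k=0$. The map $k\mapsto A_k$ is a regular section of $\bigl((V\otimes U)/E_1\bigr)\otimes\bigl(\End(U)/\C\bigr)$. By Lemma \ref{lem:lift}, it is induced by a fixed linear map $A:(V\otimes U)^*\to\End(U)$. Define a smooth $(1,0)$-form $\Psi$ on $C$, with values in $\End(V\otimes U)$, by
\[
k(\Psi u)=\tau(u,k)+(1\otimes A_k)u .
\]
It does not depend on $y$. By \eqref{eq:key}, for general $y$ we have
\begin{equation}\label{eq:Psi}
k(\Psi u)=b_k\,u\qquad(u\in E_{1,y},\ k\in E_{1,y}^\perp),
\end{equation}
where the function $b_k$ is locally the sum of a smooth function and a section of $\cO(D_y)$. Write $\Psi_p$ for the value of $\Psi$ at $p$ in a local coordinate.

\begin{lemma}\label{lem:stokes}
For general $p\in C$, no nonzero $\Psi_p$-stable subspace of $V\otimes U$ lies in $W(-p)$.
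\end{lemma}

\begin{proof}
Let $M^1\subset(V\otimes U)\otimes\cO_C$ be the kernel of evaluation. By \eqref{eq:tau}, its holomorphic sections satisfy $\db(\Psi u)=-\mu\otimes u$. So for any holomorphic subbundle $M^i\subset M^1$, the form $\Psi$ induces a holomorphic map from $M^i$ to $\bigl((V\otimes U)/M^i\bigr)\otimes K$. Let $M^{i+1}$ be its kernel. The sequence stabilizes at a $\Psi$-stable subbundle $M^\infty$, whose general fiber contains every subspace as in the statement. The trace of $\Psi$ on $M^\infty$ is a smooth $1$-form on $C$ with differential $-\operatorname{rank}(M^\infty)\mu$. By Stokes's theorem, $M^\infty=0$.
\end{proof}

Let $S$ be the normalization of a general complete intersection curve in $Y$, and pull all objects back to $S$. For a relative effective divisor $Z\subset S\times C$, let $\lambda(Z)$ be its degree on $S\times\{p\}$. Put $\lambda=\lambda(D)$, which is positive, and $d=\operatorname{rank}E_1\geq7n$. If $\cF\subset W\otimes\cO_S$ has general fiber in $W(-Z_y)$, then
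\begin{equation}\label{eq:slope}
\deg\cF\leq-\operatorname{rank}(\cF)\,\lambda(Z).
\end{equation}
To see this, evaluate $\cF$ at $\operatorname{rank}(\cF)$ general points of $C$.

\begin{proposition}\label{prop:trivial}
On $S$ we have $E_1\cong\cL^{\oplus d}$, for a line bundle $\cL$ of degree $-\lambda$.
\end{proposition}

\begin{proof}
Fix a general $p\in C$. The fiber $M^i_p$ consists of the $u$ for which $u,\Psi_pu,\dots,\Psi_p^{i-1}u$ vanish at $p$. It has codimension at most $i$. Choose a line subbundle $\cL\subset E_1$ whose fibers lie in $M_p^{d-1}$. By \eqref{eq:Psi}, $\Psi_p$ maps $E_{1,y}\cap W(-p)$ into $E_{1,y}$ for general $y$. So we have a map
\[
(1,\Psi_p,\dots,\Psi_p^{d-1}):\cL^{\oplus d}\to E_1 .
\]
By Lemma \ref{lem:stokes}, a nonzero $u\in M_p^{d-1}$ lies in $M^i_p\setminus M_p^{i+1}$ for some $i\geq d-1$. The vectors $u,\Psi_pu,\dots,\Psi_p^{d-1}u$ then lie in different steps of the filtration, so they are independent. Hence the map is an isomorphism on every fiber.

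Evaluation at $p$ kills the first $d-1$ summands. It follows that $\deg\cL=-\lambda(D')$, where $D'\geq D$ is the base divisor of $E_1$ on $S\times C$. Suppose that a component of $D'-D$ dominates $C$, and let $(y,q)$ be a general point of it. Every $u\in E_{1,y}$ vanishes at $q$ to higher order than $D_y$. So the right side of \eqref{eq:Psi} vanishes at $q$, and $E_{1,y}\subset W(-q)$ is $\Psi_q$-stable. This contradicts Lemma \ref{lem:stokes}. Hence $\lambda(D')=\lambda$.
\end{proof}

The next step is where the maximality of $n$ is used.

\begin{proposition}\label{prop:zero}
For general $y\in S$ and all $u\in E_{1,y}$, we have $f_u=0$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{eq:singular}, some $F(u)$ is nonzero on a large block $\beta$ where $\xi$ is invertible. Write $W_\beta^\pm=V^\pm\otimes U^\pm$. For general $y$, let $Z_y^\pm\leq D_y$ be the largest divisor on which the spaces $f_uW_\beta^\pm$ vanish for all $u\in E_{1,y}$. These extend to relative divisors $Z^\pm$ over $S$.

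By Propositions \ref{prop:regular} and \ref{prop:trivial}, the restriction of $e$ to a suitable summand $\cL\subset E_1$ gives a nonzero section of $\cL^{-1}\otimes W_\beta^+\otimes W_\beta^-$. Its value at a general point $(p,q)\in C\times C$ vanishes on the disjoint divisors $Z^+|_{S\times\{p\}}$ and $Z^-|_{S\times\{q\}}$. So $\lambda(Z^+)+\lambda(Z^-)\leq\lambda$. After exchanging the signs if necessary, we may assume that $Z=Z^+$ satisfies
\[
\delta:=\lambda-\lambda(Z)\geq\lambda/2 .
\]

Write $f_u=1\otimes F_u$ on $V^+\otimes U^+$, and fix $0\neq\kappa\in(V^-)^*$. Contracting $e$ with $\kappa$ gives a regular map
\[
e':E_1\otimes U^+\to W_\beta^+\otimes\cO_S,\qquad e'(u,\theta)=\xi_V^{-1}\kappa\otimes F_u\theta ,
\]
whose values vanish on $Z$. Choose a general map $v:\cL\to E_1$, and general $x\in V^+$ and $\theta_0\in U^+$. Put $w=x\otimes\theta_0$. For general $y$, the largest subdivisor of $D_y$ on which $f_vw=x\otimes F_v\theta_0$ vanishes is then $Z_y$. Contracting $e'(v,\theta_0)$ with a general linear form on $V^+$ gives a map $\theta_1:\cL\to U^+\otimes\cO_S$. It is generically a nonzero multiple of $F_v\theta_0$.

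Let $\cF_0\subset E_1$ be the kernel of $e'(\cdot,\theta_0)$. Let $\cF_1\subset\cF_0$ be the kernel of $e'(\cdot,\theta_1):\cF_0\to W\otimes\cL^{-1}$. The ranks $i_0$ of $E_1/\cF_0$ and $i_1$ of $\cF_0/\cF_1$ are at most $\dim U^+\leq n$. By \eqref{eq:slope},
\[
\deg(E_1/\cF_0)\leq-i_0(\lambda-\delta),\qquad\deg(\cF_0/\cF_1)\leq i_1\delta .
\]
For $u$ in a general fiber of $\cF_1$, we have $f_uw=0$ and $f_uf_vw=0$. Lemma \ref{lem:commutator}(2) gives $\phi_uf_vw=0$ in $H^0(K|_{D_y})$. So $\phi_u$ vanishes on $D_y-Z_y$, and $u$ vanishes on $2D_y-Z_y$. By \eqref{eq:slope} again,
\[
\deg\cF_1\leq-(d-i_0-i_1)(\lambda+\delta).
\]
The three degrees add up to $-d\lambda$. Therefore
\[
(d-2i_0-2i_1)\delta\leq i_1\lambda\leq2i_1\delta .
\]
This gives $d\leq2i_0+4i_1\leq6n$, whereas $d\geq7n$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{theorem}\label{thm:main}
A Ceresa trivial family has dimension at most $54$. Consequently, if $Z\subset M_g$ is an irreducible subvariety of dimension at least $55$, then the Ceresa cycle of a very general curve in $Z$ is torsion modulo algebraic equivalence if and only if $Z$ lies in the hyperelliptic locus.
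\end{theorem}

\begin{proof}
Suppose that a Ceresa trivial family has dimension at least $55$, and keep the notation above. By Proposition \ref{prop:zero} and Lemma \ref{lem:commutator}(1), the general fiber of $E_1$ on $S$ lies in $W(-2D_y)$. Then \eqref{eq:slope} gives $\deg E_1\leq-2d\lambda$. Proposition \ref{prop:trivial} gives $\deg E_1=-d\lambda$. As $\lambda>0$, this is a contradiction. The second statement follows from Lemma \ref{lem:baire}, together with the algebraic triviality of the Ceresa cycle of a hyperelliptic curve.
\end{proof}

\begin{corollary}\label{cor:trdeg}
Let $C$ be a smooth projective curve over an algebraically closed field of characteristic zero. Suppose that its field of moduli has transcendence degree at least $55$ over $\Q$. The following are equivalent.
\begin{enumerate}
\item The curve $C$ is hyperelliptic.
\item Its Ceresa cycle is algebraically equivalent to zero.
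\item Its Ceresa cycle is torsion modulo algebraic equivalence.
\end{enumerate}
\end{corollary}

\begin{proof}
Only $(3)\Rightarrow(1)$ needs proof. Both properties are unchanged by extensions of algebraically closed fields, so we may work over $\C$. Let $Z$ be the $\overline\Q$-Zariski closure of $[C]\in M_g(\C)$. It has dimension at least $55$. Its very general points are conjugate to $[C]$ under $\operatorname{Aut}(\C/\overline\Q)$, so they satisfy (3). Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:trop}
Let $C$ be a smooth projective curve over an algebraically closed field with a real valuation of residue characteristic zero. Let $\Gamma$ be the metrized dual graph of its stable reduction. Suppose that the edge lengths of $\Gamma$ span a $\Q$-vector space of dimension at least $55$. Then the Ceresa cycle of $C$ has infinite order modulo algebraic equivalence unless $C$ is hyperelliptic. In particular, it has infinite order if $\Gamma$ has a $K_4$ or $L_3$ minor.
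\end{corollary}

\begin{proof}
The curve descends to the algebraic closure of its field of moduli, and the edge lengths lie in the value group of that field. The valuation is trivial on $\Q$. By Abhyankar's inequality, the field has transcendence degree at least $55$, so Corollary \ref{cor:trdeg} applies. The tropical curve of a hyperelliptic curve is hyperelliptic, so it has no $K_4$ or $L_3$ minor \cite[Theorem 1.1]{Corey}.
\end{proof}

\end{document}
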